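\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Rips}{\operatorname{Rips}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Isoperimetric properties of Outer Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Outer Space, with the symmetrised Lipschitz metric,
satisfies a polynomial isoperimetric inequality in every dimension, and
that all homotopy groups of all its asymptotic cones vanish. For
$n\geq3$ both statements are false for $\Out(F_n)$ itself, whose Dehn
function is exponential.

The proof uses the order on marked metric graphs given by comparing
length functions. We obtain a form of bounded cancellation which can be
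applied at any prescribed scale, and we use it to find common lower
bounds for nearby graphs.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Outer Space \cite{CV} plays for $\Out(F_n)$ the role that a symmetric
space plays for an arithmetic group and that Teichm\"uller space plays
for a mapping class group. Francaviglia and Martino \cite{FM} made this
comparison a metric one, by studying the distance defined by stretching
factors. They ended their paper by asking about the coarse geometry of
this distance, and in particular about its asymptotic cones.

On a large scale, both model spaces are non-positively curved. For
symmetric spaces this is classical. For Teichm\"uller space, Bowditch
\cite{Bow} proved a quadratic isoperimetric inequality and showed that
the asymptotic cones are bi-Lipschitz to CAT(0) spaces. In Outer Space,
much is known about the directions which behave hyperbolically
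\cite{AK,BF,DT}, and outgoing balls are weakly convex \cite{QR}. The
known isoperimetric results concern the group, or equivalently the thick
part, and they point the other way: for $n\geq3$ the Dehn function of
$\Out(F_n)$ is exponential \cite{HV,BV,HM}. To our knowledge, neither a
subexponential isoperimetric inequality nor the simple connectivity of
the asymptotic cones was known for Outer Space in any rank $n\geq 3$.

We show that, once the thin part is put back, spheres of all dimensions
can be filled efficiently. {\em In any asymptotic cone of Outer Space, a
sphere lying in a ball of radius $s$ is null-homotopic in the concentric
ball of radius $3s$} (Theorem~\ref{cones}). {\em In Outer Space itself,
a sphere made of $m$ simplices of bounded size bounds a disc made of
polynomially many simplices of bounded size} (Theorem~\ref{iso}). Thus
the exponential Dehn function of $\Out(F_n)$, like that of
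$SL_3(\mathbb Z)$, is caused by the removal of the cusps.

Section~\ref{prel} fixes notation and introduces our main tool, the
order in which $B\leq A$ if no loop is longer in $B$ than in $A$. When an
order of this kind is a lattice one expects non-positive curvature, as
in the work of Haettel \cite{Ha}. We have no lattice here, and our task
is to find a substitute for it.

In section~\ref{heights} we recall the potential of Algom-Kfir and
Bestvina \cite{AKB}, which we view as a sum of finitely many monotone
functions $\lambda_1\geq\dots\geq\lambda_N$. By truncating it we get a
version of Cooper's Bounded Cancellation Lemma \cite{Co} whose error term
has any scale we choose, Proposition~\ref{cancel}. In
section~\ref{lower} we deduce that nearby graphs lying above a graph $O$
have a common lower bound, also above $O$. This bound may be far away.
However, if $\lambda_1,\dots,\lambda_j$ hardly change on the way down to
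$O$, then $\lambda_1,\dots,\lambda_{j+1}$ hardly change on the way down to
the new bound.

In section~\ref{order} we transfer these facts to asymptotic cones, and
in section~\ref{filling} we use them to fill cycles, by a double
induction on the dimension and on $j$. The two theorems are then proved
in sections~\ref{topology} and~\ref{isoperimetry}. The passage between
fine fillings, continuous fillings and polynomial inequalities follows
Gromov \cite{Gr}, Papasoglu \cite{Pa} and Riley \cite{Ri}; we give the
arguments, since our space is not cocompact. Our method does not
determine the degrees of the polynomials, and we return to this in
section~\ref{questions}.

\section{Preliminaries}\label{prel}

Fix $n\geq2$. We write $cv_n$ for the unprojectivised Outer Space, whose
points are the marked metric graphs of rank $n$ with all vertices of
valence at least three, and $CV_n$ for its quotient by scaling. Such a
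graph has at most $3n-3$ edges. A finite marked metric graph with
vertices of valence one or two also determines a point of $cv_n$, by
passing to its core. For $1\neq g\in F_n$, we denote by $l_A(g)$ the
length of the cyclically reduced loop representing $g$ in $A$. As in
\cite{FM}, we put
$$
\Lambda_R(A,B)=\sup_{g\neq1}\frac{l_B(g)}{l_A(g)},\qquad
d(A,B)=\log\big(\Lambda_R(A,B)\Lambda_R(B,A)\big).
$$
Then $d$ is a metric on $CV_n$, and it is the one our theorems are about.

A {\em candidate} in $A$ is a cyclically reduced loop of one of three
kinds: an embedded circle; a product $\gamma_1\gamma_2$ of two embedded
circles meeting in one point; or a loop
$\gamma_1\gamma_3\gamma_2\overline{\gamma_3}$, where $\gamma_1,\gamma_2$
are disjoint embedded circles and $\gamma_3$ is an embedded arc meeting
them only at its ends.

\begin{thm}[{White; \cite[Propositions 3.11 and 3.15]{FM}}]\label{white}
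For $A,B\in cv_n$, the number $\Lambda_R(A,B)$ is the least Lipschitz
constant of a map $A\to B$ respecting the markings. It is equal to
$l_B(\alpha)/l_A(\alpha)$ for some candidate $\alpha$ in $A$.
\end{thm}

\begin{dfn}[Order and distance]
For $A,B\in cv_n$ we write $B\leq A$ if $l_B(g)\leq l_A(g)$ for all $g$,
and we set
$$D(A,B)=\sup_{g\neq 1}\big|\log l_A(g)-\log l_B(g)\big|.$$
\end{dfn}

\begin{lem}\label{retract}
The projection $(cv_n,D)\to(CV_n,d)$ is $2$-Lipschitz and has a
$1$-Lipschitz section.
\end{lem}
\proof The distance $D$ is the maximum of $\log\Lambda_R(A,B)$ and
$\log\Lambda_R(B,A)$, and $d$ is their sum. For the section, scale each
graph so that a fixed element has length one. Both logarithms are then
non-negative.\qed

\medskip

A {\em morphism} is a map $f:A\to B$ which respects the markings and,
after a finite subdivision, is an isometry on each edge. We say that $g$
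has {\em at most $\nu$ breaks} for $f$ if it is represented by a loop in
$A$ whose composition with $f$ is an immersion outside a set of at most
$\nu$ points. The cyclically reduced representative then has the same
property, because tightening only cancels segments adjacent to those
points.

Suppose that $B\leq A$. By Theorem~\ref{white} there is a $1$-Lipschitz
map $f:A\to B$, which we may take to collapse each edge or to immerse it
at constant speed. We join $A$ to $B$ as in \cite[Section 5]{FM}, except
that we fold one turn at a time. First we shrink each edge linearly to
the length of its image. The collapsed edges form a forest, and the
resulting map to $B$ is a morphism. We make it simplicial by subdividing,
write it as a finite sequence of Stallings folds \cite{St}, and perform
each fold continuously at unit speed. We call the result a {\em
descending path} $t\mapsto A_t$.

The parameter interval of a descending path is a finite union of closed
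intervals, on each of which every function $l_{A_t}(g)$ is affine and
non-increasing. Interior points of these intervals will be called {\em
regular}. All lengths stay between $l_B$ and $\Lambda_R(B,A)\,l_B$, so the
path is Lipschitz for $D$. At a regular time during a fold we have
\begin{equation}\label{slope}
\frac{d}{dt}\,l_{A_t}(g)=-2\mu_t(g),
\end{equation}
where $\mu_t(g)$ is the number of times that the cyclically reduced loop
of $g$ crosses the turn being folded.

Finally, let $(Y,d_Y)$ be a metric space, $\omega$ a non-principal
ultrafilter, $p_i\in Y$ and $R_i\to\infty$. The corresponding {\em
asymptotic cone} consists of the sequences $(y_i)$ with
$d_Y(y_i,p_i)/R_i$ bounded, with the distance
$\lim_\omega d_Y(y_i,y_i')/R_i$, sequences at distance zero being
identified. It is a complete metric space. We place no restriction on
the base points $p_i$.

\section{Heights and cancellation}\label{heights}

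The next definition, and Lemma~\ref{detect} and
Proposition~\ref{height} below, are an unprojectivised form of the work
of Algom-Kfir and Bestvina \cite{AKB}. We include the proofs because we
need to modify them.

\begin{dfn}[Height]
A {\em class} $a$ is a non-zero element of $H_1(H;\mathbb Z/2)$, for some
subgroup $H\leq F_n$ of index at most two. Let $N$ be the number of
classes. For $A\in cv_n$ put
$$m_a(A)=\min\{l_A(g): g\in H \textrm{ represents } a\}.$$
Let $\lambda_1(A)\geq\dots\geq\lambda_N(A)$ be the numbers $\log m_a(A)$
in decreasing order. For $\theta\geq0$ put
$$
h_\theta(A)=\sum_a\log\big(m_a(A)+\theta\big)
=\sum_{i=1}^N\log\big(e^{\lambda_i(A)}+\theta\big).
$$
The {\em height} is the function $h=h_0=\lambda_1+\dots+\lambda_N$.
\end{dfn}

The functions $\log m_a$ and $\lambda_i$ are monotone for our order, and
they increase by $t$ when the graph is scaled by $e^t$. Hence they are
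$1$-Lipschitz for $D$.

\begin{lem}\label{detect}
Let $t$ be a regular time of a descending path, and let $g\neq1$. There
are a candidate $\alpha$ in $A_t$ and a class $a$ such that
$m_a(A_s)=l_{A_s}(\alpha)$ for all $s$ near $t$, and
$$
-\frac{d}{dt}\log l_{A_t}(g)\leq-\frac{d}{dt}\log l_{A_t}(\alpha).
$$
\end{lem}
\proof Take $s<t$ in the same interval of linearity, and a candidate
$\alpha$ in $A_t$ realising $\Lambda_R(A_t,A_s)$. The inequality holds
because all lengths are affine on $[s,t]$.

The loop $\alpha$ lifts to an embedded circle in a cover of degree at
most two. Indeed, if $\alpha$ is not itself embedded, we may use a
homomorphism to $\mathbb Z/2$ which is non-zero on both $\gamma_1$ and
$\gamma_2$. Let $a$ be the class of this circle. Any loop in the class $a$
crosses every edge of the circle. So, up to orientation, every other
cyclically reduced loop in the class is strictly longer. Since the set
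of lengths is discrete, it is longer by a definite factor. The circle
therefore remains shortest in all graphs which are $D$-close to
$A_t$.\qed

\begin{prop}\label{height}
If $B\leq A$ then $D(A,B)\leq h(A)-h(B)$.
\end{prop}
\proof Along a descending path, all the $\log m_a$ are Lipschitz and
non-increasing. By Lemma~\ref{detect}, for each $g$ and almost every $t$
we have $-\frac d{dt}\log l_{A_t}(g)\leq-\frac d{dt}h(A_t)$. Now
integrate.\qed

\medskip

If a loop has few breaks, then we can ignore the short classes in this
estimate, at the price of an additive error.

\begin{prop}[Cancellation at scale $\theta$]\label{cancel}
Let $f:A\to B$ be a morphism, and suppose that $g\neq1$ has at most $\nu$
breaks for $f$. Then for every $\theta\geq0$,
$$
l_A(g)+\nu\theta\ \leq\ e^{\,h_\theta(A)-h_\theta(B)}\,
\big(l_B(g)+\nu\theta\big).
$$
\end{prop}
\proof The descending path defined by $f$ consists only of folds, and $g$
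has at most $\nu$ breaks for each of the induced maps $A_t\to B$. Every
crossing of the turn being folded is a break, so $\mu_t(g)\leq\nu$.

Let $t$ be a regular time with $\mu_t(g)\geq1$, and take $\alpha$ and $a$
from Lemma~\ref{detect}. By~(\ref{slope}) we have $\mu_t(\alpha)\geq1$ and
$l_{A_t}(\alpha)/\mu_t(\alpha)\leq l_{A_t}(g)/\mu_t(g)$. Therefore
$$
\frac{l_{A_t}(\alpha)+\theta}{\mu_t(\alpha)}
\leq\frac{l_{A_t}(g)}{\mu_t(g)}+\theta
\leq\frac{l_{A_t}(g)+\nu\theta}{\mu_t(g)}.
$$
Taking reciprocals we get, for almost every such $t$,
$$
-\frac d{dt}\log\big(l_{A_t}(g)+\nu\theta\big)
\leq-\frac d{dt}\log\big(m_a(A_t)+\theta\big)
\leq-\frac d{dt}h_\theta(A_t).
$$
When $\mu_t(g)=0$ the left hand side vanishes, while the right hand side
is non-negative. The result follows by integration.\qed

\begin{rmk}
Letting $\theta\to\infty$ gives
$l_A(g)-l_B(g)\leq\nu\sum_a(m_a(A)-m_a(B))$, which is a form of the usual
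Bounded Cancellation Lemma. We shall need values of $\theta$ much smaller
than the volume of $A$.
\end{rmk}

\section{Common lower bounds}\label{lower}

Let $O\leq A$. Any graph which lies above $O$ and within distance $r$ of
$A$ dominates both $l_O$ and $e^{-r}l_A$. To find a common lower bound for
all such graphs, we therefore look for a graph dominated by a multiple of
$l_O+e^{-r}l_A$. Of course $O$ is one. The point of the next result is
that we can stop much earlier.

\begin{prop}[Lower bounds]\label{bound}
There is a constant $C=C(n)$ with the following property. Let $O\leq A$
in $cv_n$, let $0\leq j<N$ and $r\geq0$, and put
$\rho=\sum_{i\leq j}(\lambda_i(A)-\lambda_i(O))$. Then there is a graph
$W\geq O$ such that
$$
\lambda_{j+1}(W)\geq\lambda_{j+1}(A)-r
\qquad\textrm{and}\qquad
l_W\leq Ce^{\rho}\big(l_O+e^{-r}l_A\big).
$$
\end{prop}
\proof Put $L=e^{\lambda_{j+1}(A)}$ and $\theta=e^{-r}L$. Call an edge of
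$A$ {\em long} if its length is at least $L/12n$, and let $c(g)$ be the
number of long edges, counted with multiplicity, in the cyclically
reduced loop of $g$. Then
\begin{equation}\label{count}
\theta\,c(g)\leq 12n\,e^{-r}l_A(g).
\end{equation}

We first claim that if $m_a(A)\geq L$, then $c(g)\geq1$ for every $g$
representing $a$. Otherwise $a$ is carried by a connected subgraph of the
corresponding cover which contains no lift of a long edge. This subgraph
has volume less than $L/2$. In a connected graph, every class modulo two
is represented by a loop crossing each edge at most twice: double the
edges outside the cycle and take an Euler circuit. So $m_a(A)<L$, and the
claim is proved. By the definition of $L$, it applies to at least $j+1$
classes.

Next we fold completely everything except the long edges. Let $f:A\to O$
be $1$-Lipschitz, collapsing each edge or immersing it at constant speed,
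and let $\tilde f$ be an equivariant lift to the universal covers. Let $K$
be a component of the complement of the open long edges, possibly a
single vertex. Let $T_K$ be a component of its preimage in the universal
cover, with stabiliser $H_K$. The finite graph $K'=\tilde f(T_K)/H_K$
immerses in $O$, and $f$ induces a $1$-Lipschitz homotopy equivalence
$K\to K'$. Replace each $K$ by $K'$, attaching the long edges at the
images of their ends. Give each long edge the length of its $f$-image
plus $\sigma$, where $0\leq\sigma\leq\theta$, and call the resulting marked
graph $G_\sigma$. In $G_0$ a forest may be collapsed.

The map $f$ factors as a $1$-Lipschitz map $A\to G_0$ followed by a
morphism $G_0\to O$, so $O\leq G_0\leq A$. For $\sigma>0$, the cyclically
reduced loop of $g$ in $G_\sigma$ crosses the same long edges as in $A$.
It either lies in some $K'$, or it consists of $c(g)$ long edges and
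$c(g)$ reduced, possibly trivial, paths in the graphs $K'$. Hence
$$l_{G_\sigma}(g)=l_{G_0}(g)+\sigma c(g),$$
and $g$ has at most $2c(g)$ breaks for $G_0\to O$. Moreover,
$\lambda_{j+1}(G_\theta)\geq\log\theta$ by our claim.

Follow the path $G_\sigma$ from $G_\theta$ to $G_0$, and continue by
folding $G_0$ to $O$. If $\lambda_{j+1}>\log\theta$ all along this path,
then $W=O$ is as required. Otherwise let $W$ be the first point at which
$\lambda_{j+1}=\log\theta$. It remains to bound $l_W$.

Let $W'$ be the later of the two points $W$ and $G_0$. Then
$O\leq W'\leq A$ and $l_W\leq l_{W'}+\theta c$, and each $g$ has at most
$2c(g)$ breaks for the morphism $W'\to O$. In the sum
$$
h_\theta(W')-h_\theta(O)
=\sum_{i=1}^N\log\frac{e^{\lambda_i(W')}+\theta}{e^{\lambda_i(O)}+\theta},
$$
a term with $i\leq j$ is at most $\lambda_i(A)-\lambda_i(O)$. A term with
$i>j$ is at most $\log2$, because then $e^{\lambda_i(W')}\leq\theta$.
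Proposition~\ref{cancel} now gives
$$
l_W(g)\leq l_{W'}(g)+2\theta c(g)\leq
2^Ne^\rho\big(l_O(g)+2\theta c(g)\big).
$$
By~(\ref{count}) we may take $C=24n\,2^N$.\qed

\section{The order on an asymptotic cone}\label{order}

Let $(X,D)$ be an asymptotic cone of $(cv_n,D)$, with base points $P_i$
and scaling constants $R_i$. For $x=(A_i)$ and $y=(B_i)$ in $X$, we write
$y\leq x$ if
$$\lim_\omega\frac{\log\Lambda_R(A_i,B_i)}{R_i}\leq0.$$
This does not depend on the representatives. When it holds we can
rescale the $B_i$, without changing $y$, so that $B_i\leq A_i$ for all
$i$. For $t\in\mathbb R$ we put $x+t=(e^{tR_i}A_i)$. We also put
$$
\lambda_k(x)=\lim_\omega\frac{\lambda_k(A_i)-\lambda_k(P_i)}{R_i},
\qquad h=\lambda_1+\dots+\lambda_N.
$$
Because of the normalisation, these numbers need no longer be in
decreasing order; this will not matter. An {\em $\eps$-path} is a finite
sequence of points in which consecutive terms are at distance at most
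$\eps$.

\begin{prop}\label{axioms}
The relation $\leq$ is a partial order on $X$, preserved by the
translations $x\mapsto x+t$. It has the following properties.
\begin{enumerate}
\item For $t\geq0$, we have $D(x,y)\leq t$ if and only if
$x-t\leq y\leq x+t$.
\item Each $\lambda_k$ is monotone, and $\lambda_k(x+t)=\lambda_k(x)+t$. If
$y\leq x$ then $D(x,y)\leq h(x)-h(y)$.
\item If $y\leq x$, then for every $\eps>0$ there is a decreasing
$\eps$-path from $x$ to $y$.
\item Let $o\leq x$, $0\leq j<N$ and $r\geq0$, and put
$\rho=\sum_{k\leq j}(\lambda_k(x)-\lambda_k(o))$. There is $w\geq o$, with
$\lambda_{j+1}(w)\geq\lambda_{j+1}(x)-r$, such that $w-\rho\leq y$
whenever $y\geq o$ and $y\geq x-r$.
\end{enumerate}
\end{prop}
\proof The first sentence and (1) follow from the definitions, and (2)
from Proposition~\ref{height}. For (3), choose representatives
$B_i\leq A_i$ and a positive integer $q\geq(h(x)-h(y))/\eps$. Divide a
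descending path from $A_i$ to $B_i$ into $q$ parts with equal drops in
height, pass to the limit, and use (2).

For (4), choose representatives $O_i\leq A_i$ and apply
Proposition~\ref{bound} with $rR_i$ in place of $r$. We get graphs $W_i$
with
$$l_{O_i}\leq l_{W_i}\leq Ce^{\rho_i}\big(l_{O_i}+e^{-rR_i}l_{A_i}\big),$$
where $\lim_\omega\rho_i/R_i=\rho$. They define a point $w\geq o$ with the
required bound on $\lambda_{j+1}$. If $y=(B_i)$ lies above $o$ and $x-r$,
then the expression in brackets is at most $e^{\eps_iR_i}l_{B_i}$, for some
$\eps_i$ with $\lim_\omega\eps_i=0$. Hence $w\leq y+\rho$.\qed

\medskip

This proposition and completeness are all that we shall use about $X$. In
particular, the constants chosen below depend on $n$ but not on the cone.

\section{Filling cycles}\label{filling}

For $Y\subset X$, let $\Rips_\eps(Y)$ be the simplicial complex whose
simplices are the finite subsets of $Y$ of diameter at most $\eps$. An
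{\em $\eps$-chain} is a finite integral combination of ordered tuples
$(x_0,\dots,x_k)$ of diameter at most $\eps$. Its {\em vertices} are the
entries of the tuples which occur in it. We use the augmented chain
complex, so these chains compute the reduced homology of the Rips
complex.

\begin{dfn}[Control]
A chain $z$ is {\em $(j,\eta,R)$-controlled} by $o\in X$ if it is an
$\eta$-chain and each of its vertices $x$ satisfies
$$
x\geq o,\qquad h(x)\leq h(o)+R,\qquad
\lambda_i(x)\leq\lambda_i(o)+\eta\ \textrm{ for all } i\leq j.
$$
A chain is {\em $\eps$-between $o$ and $z$} if it is an $\eps$-chain and
each of its vertices $y$ satisfies $o-\eps\leq y\leq x+\eps$ for some
vertex $x$ of $z$.
\end{dfn}

For $k\geq0$ and $0\leq j\leq N$ we consider the following statement.

\begin{quote}
$H(k,j)$. For all $\eps,R>0$ there is $\eta>0$ such that, for every
$o\in X$, every $k$-cycle $z$ which is $(j,\eta,R)$-controlled by $o$
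bounds a chain which is $\eps$-between $o$ and $z$.
\end{quote}

We are really interested in $j=0$. The plan is to push a cycle down
towards $o$ in small steps, beginning with its faces of lower dimension.
The fillings given by induction may be large. However, a point which lies
below $x$, and has almost the same height, is close to $x$. So we can make
a filling small by discarding its lower part.

In the proofs, $\alpha\ll\beta$ means that $\alpha>0$ is chosen after
$\beta$ and is sufficiently small. We write $O(\alpha)$ for a quantity
bounded by $\alpha$ times a constant depending only on $n$.

\begin{lem}[Local pushing]\label{push}
Assume $H(i,0)$ for all $i<k$. Given $R,\delta,\beta>0$, every sufficiently
small $\eta>0$ has the following property. Let $z$ be a $k$-chain which is
$(0,\eta,R)$-controlled by $o$. Let $c\geq h(o)$, and suppose that
$h\leq c+\delta$ on the vertices of $z$. Then to each face $\tau$ of
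dimension less than $k$ of a simplex of $z$ we can assign $\beta$-chains
$\varphi\tau$ and $P\tau$ such that
\begin{itemize}
\item[(a)] $\partial P\tau=\tau-\varphi\tau-P\partial\tau$;
\item[(b)] if $y$ is a vertex of $\varphi\tau$ or $P\tau$, and $x$ is a
vertex of $\tau$, then $y\geq o-\beta$ and
$x-\delta-\beta\leq y\leq x+\beta$;
\item[(c)] $h\leq c+\beta$ on the vertices of $\varphi\tau$.
\end{itemize}
Here $\varphi$ and $P$ are extended linearly, and in degree $-1$ they are
the identity and zero respectively.
\end{lem}
\proof We argue by induction on $i=\dim\tau$, for all $\beta$ at once.
Choose $\eta\ll\beta'\ll\alpha\ll\alpha'\ll\beta$, and suppose that the
faces of dimension less than $i$ have been treated with $\beta'$ in place
of $\beta$. Let $x$ be a vertex of $\tau$. By (a),
\begin{equation}\label{bdry}
\partial(\tau-P\partial\tau)=\varphi\partial\tau.
\end{equation}

If $i=0$, let $b$ be the $0$-chain $(o)$. If $i>0$, the cycle
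$\varphi\partial\tau$ is $(0,\beta',R+1)$-controlled by $o-\beta'$, and we
let $b$ be a filling of it given by $H(i-1,0)$ with $\eps=\alpha$. In both
cases $b$ is an $\alpha$-chain with $\partial b=\varphi\partial\tau$, and
$h\leq c+O(\alpha)$ on its vertices.

The vertices of the cycle $\tau-P\partial\tau-b$ lie above $o-O(\alpha)$
and below $x+O(\alpha)$. By $H(i,0)$ this cycle bounds an $\alpha'$-chain
$B$ whose vertices lie above $o-2\alpha'$ and below $x+2\alpha'$. Let
$P\tau$ be the sum of those terms of $B$ which have a vertex of height
greater than $c$, and put
$$
\varphi\tau=\tau-P\partial\tau-\partial P\tau=b+\partial(B-P\tau).
$$
The first expression gives (a), and the second gives (c).

If $y$ is a vertex of $B$ with $h(y)>c$, then
Proposition~\ref{axioms}(2) gives
$$D(x+2\alpha',y)\leq h(x)+2N\alpha'-h(y)\leq\delta+2N\alpha'.$$
So every vertex of $P\tau$ lies above $x-\delta-O(\alpha')$. This proves
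(b) for $P\tau$. It follows for $\varphi\tau$ from the first expression
and the inductive hypothesis.\qed

\medskip

In the top dimension we cannot appeal to $H(k,0)$. This is where we use
the common lower bounds.

\begin{lem}[One step down]\label{step}
Let $k\geq1$ and $j<N$. Assume $H(k,j+1)$, and $H(i,0)$ for all $i<k$.
Given $\eps,R>0$, there is $\delta\in(0,\eps]$ such that, for every
$\gamma>0$, the following holds for all sufficiently small $\eta>0$.

Let $z$ be a $k$-cycle which is $(j,\eta,R')$-controlled by $o$, where
$\delta\leq R'\leq R$. Then there is a $k$-cycle $z'$ such that
\begin{itemize}
\item $z'$ is $\gamma$-between $o$ and $z$;
\item $h\leq h(o)+R'-\delta+\gamma$ on the vertices of $z'$;
\item $z-z'$ bounds a chain which is $\eps$-between $o$ and $z$.
\end{itemize}
\end{lem}
\proof Choose $\delta\leq\eps$ so that $3\delta$ can serve as $\eta$ in
$H(k,j+1)$, for the constants $\eps/2$ and $R+1$. Note that $\delta$ does
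not depend on $\gamma$. Now choose
$\eta\ll\beta\ll\alpha\ll\min(\gamma,\delta)$, and apply Lemma~\ref{push}
with $c=h(o)+R'-\delta$.

Write $z=\sum n_\sigma\sigma$. Fix a simplex $\sigma$ of $z$ and a vertex
$x$ of $\sigma$. All the vertices $y$ of $\sigma$, $P\partial\sigma$ and
$\varphi\partial\sigma$ satisfy
$$y\geq o-\beta,\qquad x-2\delta\leq y\leq x+2\beta.$$
Apply Proposition~\ref{axioms}(4) to the pair $o-\beta\leq x$, with
$r=2\delta$. The control on $z$ gives $\rho\leq j(\eta+\beta)=O(\beta)$.
So the point $u=w-\rho$ lies below all these vertices, and
\begin{equation}\label{target}
u\geq o-O(\beta),\qquad
\lambda_{j+1}(u)\geq\lambda_{j+1}(x)-2\delta-O(\beta).
\end{equation}
In particular $\varphi\partial\sigma$, which is a cycle as in
(\ref{bdry}), is $(0,\beta,R+1)$-controlled by $u$. By $H(k-1,0)$ it bounds
a chain $b_\sigma$ which is $\alpha$-between $u$ and
$\varphi\partial\sigma$. Then
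$$z_\sigma=\sigma-P\partial\sigma-b_\sigma$$
is a cycle and an $\alpha$-chain, and its vertices satisfy
$u-\alpha\leq y\leq x+O(\alpha)$. By~(\ref{target}), the difference
$\lambda_i(y)-\lambda_i(u-\alpha)$ is $O(\alpha)$ for $i\leq j$, and it is
at most $2\delta+O(\alpha)$ for $i=j+1$. Thus $z_\sigma$ is
$(j+1,3\delta,R+1)$-controlled by $u-\alpha$. By the choice of $\delta$, it
bounds a chain which is $\eps/2$-between $u-\alpha$ and $z_\sigma$, and
hence $\eps$-between $o$ and $z$.

Put $z'=\sum n_\sigma b_\sigma$. Since $\partial z=0$, we have
$z-z'=\sum n_\sigma z_\sigma$. So $z'$ is a cycle and the third assertion
holds. Each $b_\sigma$ is $O(\alpha)$-between $o$ and $z$, and by
Lemma~\ref{push}(c) its vertices have height at most $c+O(\alpha)$. This
gives the first two assertions.\qed

\begin{thm}[Filling cycles]\label{cycles}
The statement $H(k,j)$ holds for all $k$ and $j$.
\end{thm}
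\proof For $k=0$, join each vertex to $o$ using
Proposition~\ref{axioms}(3). For $j=N$, all the vertices of $z$ are within
$N\eta$ of $o$ by Proposition~\ref{axioms}(2), and we take the cone over
$z$ with apex $o$. We now use increasing induction on $k$ and decreasing
induction on $j$, so that Lemma~\ref{step} is available.

Let $\delta$ be given by that lemma for $\eps/2$ and $R$, and let
$\eta(\gamma)\leq\gamma$ be a value of $\eta$ which works for $\gamma$.
Suppose that $(N+1)\gamma\leq\delta/2$. Then the lemma replaces a cycle
which is $(j,\eta(\gamma),R')$-controlled by $o$ with one which is
$(j,3\gamma,R'-\delta/2)$-controlled by $o-\gamma$.

Put $S=\lceil 2R/\delta\rceil$. Choose $\gamma_S,\dots,\gamma_1>0$, in this
order, so that
$$
(N+1)\gamma_s\leq\delta/2,\qquad \gamma_s\leq\eps/2S,\qquad
3\gamma_s\leq\eta(\gamma_{s+1})\ \textrm{ for } s<S,
$$
and let $\eta=\eta(\gamma_1)$. Starting from a cycle $z$ which is
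$(j,\eta,R)$-controlled by $o$, we apply the lemma with
$\gamma_1,\gamma_2,\dots$ until $R'<\delta$. This takes at most $S$ steps.
The last cycle is controlled by a point $o'$ with
$o-\eps/2\leq o'\leq o$, and all its vertices are within
$\delta\leq\eps/2$ of $o'$. We fill it by the cone with apex $o'$. Since
$\sum\gamma_s\leq\eps/2$, every chain we have used is $\eps$-between $o$
and $z$, and their sum has boundary $z$.\qed

\medskip

For loops, the same argument gives discs and not only chains.

\begin{prop}[Filling loops]\label{loops}
For all $\eps,R>0$ and $0\leq j\leq N$ there is $\eta>0$ with the following
property. Let $z$ be a closed $\eta$-path whose vertices satisfy the
inequalities of $(j,\eta,R)$-control by $o$. Then $z$ is null-homotopic in
$\Rips_\eps(Y)$, where $Y$ is the set of points $y$ such that
$o-\eps\leq y\leq x+\eps$ for some vertex $x$ of $z$.
\end{prop}
\proof We use decreasing induction on $j$. For $j=N$ the cone with apex
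$o$ is a disc. For the inductive step we need Lemma~\ref{step} with closed
paths in place of cycles, and with a free homotopy in place of the chain
bounded by $z-z'$. We keep the notation of its proof.

For each vertex $x$ of $z$, follow a decreasing $\beta$-path from $x$ to
$o$ as far as its first point of height at most $c$. Call this point
$\varphi x$ and the path so far $Px$. The earlier points are within $\delta$
of $x$ by Proposition~\ref{axioms}(2), so (b) and (c) of Lemma~\ref{push}
hold. For an edge $\sigma=(x,x')$ of $z$, find $u$ as before. Let $b_\sigma$
be an $\alpha$-path which decreases from $\varphi x$ to $u$ and then
increases to $\varphi x'$. The paths $\sigma$, $Px'$, $b_\sigma$ and $Px$,
suitably oriented, form a closed path $z_\sigma$. Its vertices satisfy the
same inequalities as before, so it is null-homotopic in the required
complex by the case $j+1$. Hence $z$ is freely homotopic there to the
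concatenation $z'$ of the $b_\sigma$, which also satisfies the same
inequalities as before. The iteration in the proof of
Theorem~\ref{cycles} now applies without change.\qed

\section{The topology of asymptotic cones}\label{topology}

We write $B(p,s)$ for a closed ball. Fix $p\in X$, and put
$$Y_\eps=\Rips_\eps\big(B(p,1+\eps)\big).$$
By Proposition~\ref{axioms}(1), the ball is the set of points lying
between $p-1-\eps$ and $p+1+\eps$. So $Y_\eps$ is connected, by
Proposition~\ref{axioms}(3). We pass from homology to homotopy by the
argument known as the eventual Hurewicz theorem (see \cite{Fe}).

\begin{prop}\label{hurewicz}
For all $k\geq0$ and $\eps>0$ there is $\eta=\eta(n,k,\eps)\in(0,\eps]$ such
that every map $S^k\to Y_\eta$ is null-homotopic in $Y_\eps$.
\end{prop}
\proof For $\eta\leq1$, a chain in $Y_\eta$ is $(0,\eta,4N)$-controlled by
$p-1-\eta$, and its vertices lie below $p+1+\eta$. Apply
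Theorem~\ref{cycles} and Proposition~\ref{loops} with $\eps/2$. We see
that, for small $\eta$, the inclusion $Y_\eta\to Y_\eps$ is trivial on
$\tilde H_k$ and on $\pi_1$. This settles the cases $k\leq1$.

Let $k\geq2$. By induction we can choose
$\eta_0\leq\eta_1\leq\dots\leq\eta_k=\eps$ so that
$Y_{\eta_0}\to Y_{\eta_1}$ is trivial on $H_k$, and
$Y_{\eta_i}\to Y_{\eta_{i+1}}$ is trivial on $\pi_i$ for $1\leq i<k$. Let
$Z$ be obtained from $Y_{\eta_1}$ by coning off its $(k-1)$-skeleton. The
inclusion $Y_{\eta_1}\to Y_\eps$ extends over $Z$: we successively map the
cone over the $i$-skeleton into $Y_{\eta_{i+1}}$. The complex $Z$ is
$(k-1)$-connected, and any map $S^k\to Y_{\eta_0}$ is null-homologous in it.
By the Hurewicz theorem such a map is null-homotopic in $Z$, and hence in
$Y_\eps$.\qed

\medskip

The {\em mesh} of a map from the vertices of a simplicial complex to a
metric space is the largest distance between the images of adjacent
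vertices. By relative simplicial approximation \cite{Ze}, a
null-homotopic simplicial map on a triangulated sphere $\Sigma$ extends
simplicially to a subdivision of the cone over $\Sigma$ in which $\Sigma$
is not subdivided. We call such a subdivision a {\em disc bounded by
$\Sigma$}. Note also that a rescaled asymptotic cone is again an asymptotic
cone, so Proposition~\ref{hurewicz} holds at every scale.

\begin{prop}\label{balls}
Let $k\geq0$ and $s,\eps>0$. Every continuous map $f:S^k\to B(p,s)\subset X$
extends to a continuous map of the $(k+1)$-disc into $B(p,(1+\eps)s)$.
\end{prop}
\proof We use induction on $k$. Choose $q\in(0,1)$ with
$(1+q)/(1-q)\leq1+\eps$. We first extend $f$ to the disc minus the
interiors of finitely many disjoint interior discs, which we call holes.
The extension will take values in $B(p,(1+q)s)$, and the boundary of each
hole will have image of diameter at most $qs$.

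Let $\eps'=q/6^{k+1}$, and take $\eta$ from Proposition~\ref{hurewicz} for
$\eps'$. Triangulate $S^k$ so that the image of each simplex has diameter
at most $\eta s$. Then $f$ extends to the vertices of a disc bounded by this
triangulation, with mesh at most $\eps's$ and with values in
$B(p,(1+\eps')s)$. For $i=1,\dots,k$ in turn, we extend continuously over
the interior $i$-simplices so that each has image of diameter at most
$6^i\eps's$. This is possible by the inductive hypothesis, since the image
of the boundary of such a simplex has diameter at most
$2\cdot6^{i-1}\eps's$. Now make a hole in each $(k+1)$-simplex, and extend
over the remaining collar by projecting to the boundary of the simplex.
This gives the extension we wanted.

Repeat the construction in each hole, with $qs$ in place of $s$ and a point
in the image of its boundary in place of $p$, and so on. All the values lie
within $(1+q)(1+q+q^2+\cdots)s\leq(1+\eps)s$ of $p$. In the same way, the
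values taken inside a hole of the $m$-th generation lie in a ball of
radius $(1+\eps)q^ms$. Since $X$ is complete, the map extends continuously
to the points which lie in a hole of every generation.\qed

\begin{thm}[Asymptotic cones]\label{cones}
Let $\mathcal C$ be any asymptotic cone of $(CV_n,d)$. For every $k\geq0$,
every continuous map $S^k\to B(p,s)\subset\mathcal C$ is null-homotopic in
$B(p,3s)$. In particular, $\mathcal C$ is path connected and all its
homotopy groups vanish.
\end{thm}
\proof By Lemma~\ref{retract}, there are an asymptotic cone $X$ of $cv_n$
and a $2$-Lipschitz map $X\to\mathcal C$ with a $1$-Lipschitz section. Lift
the sphere to $X$, apply Proposition~\ref{balls} with $\eps=1/2$, and
project.\qed

\section{Isoperimetric inequalities}\label{isoperimetry}

We now return to Outer Space. Proposition~\ref{hurewicz} holds with the
same constants in all cones, whatever the base points, and this gives a
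uniform statement.

\begin{lem}\label{uniform}
For all $k\geq0$ and $\eps\in(0,1/2]$ there is $\eta>0$ such that, for every
triangulation $\Sigma$ of $S^k$, there is a constant $M$ with the following
property. Let $R\geq M$, and let $f$ map the vertices of $\Sigma$ to $cv_n$,
with mesh at most $\eta R$ and with image of diameter at most $R$. Then $f$
extends to the vertices of a disc bounded by $\Sigma$ and having at most $M$
simplices, with mesh at most $\eps R$ and with image of diameter at most
$3R$.
\end{lem}
\proof Take $\eta$ from Proposition~\ref{hurewicz} for $\eps/2$. Suppose
that the statement fails for some $\Sigma$, and let $f_i$ and $R_i$ be a
counterexample for $M=i$. Form the asymptotic cone with scaling constants
$R_i$ and base point $p=(f_i(v))$, where $v$ is a fixed vertex. The limit of
the $f_i$ is a simplicial map $\Sigma\to Y_\eta$. It extends to a simplicial
map $\Delta\to Y_{\eps/2}$ on a disc $\Delta$ bounded by $\Sigma$. Choose
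representatives for the images of the finitely many new vertices. For
$\omega$-almost every $i$, they extend $f_i$ to $\Delta$ with mesh at most
$\eps R_i$ and diameter at most $3R_i$. This is a contradiction once $i$
exceeds the number of simplices of $\Delta$.\qed

\begin{lem}[Halving the mesh]\label{halve}
For each $q\geq1$ there is $M\geq2$ with the following property. Let $K$ be
a finite simplicial complex of dimension at most $q$, let $s\geq1$ and
$R\geq Ms$, and let $f$ map the vertices of $K$ to $cv_n$ with mesh at most
$R$. Then $f$ extends, with mesh at most $R/2$, to a subdivision of $K$ in
which each simplex is divided into at most $M$ simplices. The simplices
whose image has diameter at most $s$ are not subdivided.
\end{lem}
\proof Put $\eps_q=1/2$. For $i=q,\dots,1$, let $\eps_{i-1}\leq\eps_i$ be a
value of $\eta$ given by Lemma~\ref{uniform} for $S^{i-1}$ and
$\eps=\eps_i/6^i$. We subdivide one skeleton at a time, so that on each
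$i$-simplex of $K$ the mesh is at most $\eps_iR$ and the image has diameter
at most $6^iR$.

If $M\geq1/\eps_0$, a simplex whose image has diameter at most $s$ already
satisfies these conditions. So do its faces, and we leave them alone. For
any other $i$-simplex, the subdivided boundary has mesh at most
$\eps_{i-1}R$ and image of diameter at most $2\cdot6^{i-1}R$. We fill it by
Lemma~\ref{uniform}, applied at the scale $2\cdot6^{i-1}R$. By induction on
$i$, the triangulations of boundaries which occur belong to a finite list
depending only on $n$ and $q$. So one constant $M$ suffices.\qed

\begin{thm}[Polynomial isoperimetric inequalities]\label{iso}
For all $n\geq2$ and $k\geq1$ there is a constant $c$ with the following
property. Let $\Sigma$ be a triangulation of $S^k$ with $m$ simplices of
dimension $k$, and let $f$ map its vertices to $(CV_n,d)$ with mesh at most
$s$, where $s\geq1$. Then $f$ extends, with mesh at most $cs$, to the
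vertices of a disc bounded by $\Sigma$ which has at most $c\,m^c$ simplices
of dimension $k+1$.

In particular, the coarse Dehn function of Outer Space is bounded by a
polynomial.
\end{thm}
\proof Lift $f$ to $cv_n$ by the section of Lemma~\ref{retract}. Since
$\Sigma$ is connected, the image has diameter at most $ms$. Extend $f$ to the
cone over $\Sigma$ by sending the apex to a point of the image; the mesh is
then at most $ms$. Apply Lemma~\ref{halve}, with $q=k+1$, until the bound on
the mesh is less than $Ms$. This takes at most $\log_2m$ steps, and $\Sigma$
is never subdivided. The resulting disc has at most
$mM^{\log_2m}=m^{1+\log_2M}$ simplices of dimension $k+1$. Projecting back
to $CV_n$ at most doubles the mesh.\qed

\begin{rmk}
The group $\Out(F_n)$ acts properly and cocompactly on any thick part of
$CV_n$. For $n\geq3$ its Dehn function is exponential, so the discs of
Theorem~\ref{iso} cannot be kept in a fixed thick part, even when the loops
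are.
\end{rmk}

\section{Some open questions}\label{questions}

\subsection{The exponents.}
Each of our steps down may multiply the size of a cycle by a constant, and
so we get no useful value for the exponent in Theorem~\ref{iso}. Is the
Dehn function of Outer Space quadratic for $n\geq3$? More generally, do the
Euclidean isoperimetric inequalities hold, and is there a bounded combing
by quasi-geodesics?

\subsection{Dimension and flats.}
Theorem~\ref{cones} gives weak contractibility. If the cones have finite
topological dimension, then it also implies that they are absolute
retracts, and so contractible. A chain of non-trivial proper free factor
systems has at most $2n-2$ terms, and each term can be shrunk at its own
rate. Is $2n-2$ the dimension of the cones? What is the largest dimension
of a quasi-flat?

\subsection{Curvature.}
Are the asymptotic cones of Outer Space bi-Lipschitz to CAT(0) spaces, as
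those of Teichm\"uller space are?

\begin{thebibliography}{99}

\bibitem{AK} Y. Algom-Kfir, {\em Strongly contracting geodesics in Outer
Space}, Geom. Topol. 15 (2011).

\bibitem{AKB} Y. Algom-Kfir and M. Bestvina, {\em Asymmetry of Outer
Space}, Geom. Dedicata 156 (2012).

\bibitem{BF} M. Bestvina and M. Feighn, {\em Hyperbolicity of the complex
of free factors}, Adv. Math. 256 (2014).

\bibitem{Bow} B. H. Bowditch, {\em Large-scale rank and rigidity of the
Teichm\"uller metric}, J. Topol. 9 (2016).

\bibitem{BV} M. R. Bridson and K. Vogtmann, {\em The Dehn functions of
$\Out(F_n)$ and $\operatorname{Aut}(F_n)$}, Ann. Inst. Fourier 62 (2012).

\bibitem{Co} D. Cooper, {\em Automorphisms of free groups have finitely
generated fixed point sets}, J. Algebra 111 (1987).

\bibitem{CV} M. Culler and K. Vogtmann, {\em Moduli of graphs and
automorphisms of free groups}, Invent. Math. 84 (1986).

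\bibitem{DT} S. Dowdall and S. J. Taylor, {\em Contracting orbits in Outer
space}, Math. Z. 293 (2019).

\bibitem{Fe} S. Ferry, {\em Homotoping $\eps$-maps to homeomorphisms},
Amer. J. Math. 101 (1979).

\bibitem{FM} S. Francaviglia and A. Martino, {\em Metric properties of
Outer Space}, Publ. Mat. 55 (2011); arXiv:0803.0640.

\bibitem{Gr} M. Gromov, {\em Asymptotic invariants of infinite groups},
London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem{Ha} T. Haettel, {\em Lattices, injective metrics and the
$K(\pi,1)$ conjecture}, Algebr. Geom. Topol. 24 (2024).

\bibitem{HM} M. Handel and L. Mosher, {\em Lipschitz retraction and
distortion for subgroups of $\Out(F_n)$}, Geom. Topol. 17 (2013).

\bibitem{HV} A. Hatcher and K. Vogtmann, {\em Isoperimetric inequalities
for automorphism groups of free groups}, Pacific J. Math. 173 (1996).

\bibitem{Pa} P. Papasoglu, {\em On the asymptotic cone of groups satisfying
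a quadratic isoperimetric inequality}, J. Differential Geom. 44 (1996).

\bibitem{QR} Y. Qing and K. Rafi, {\em Convexity of balls in outer space},
Groups Geom. Dyn. 15 (2021).

\bibitem{Ri} T. R. Riley, {\em Higher connectedness of asymptotic cones},
Topology 42 (2003).

\bibitem{St} J. R. Stallings, {\em Topology of finite graphs}, Invent.
Math. 71 (1983).

\bibitem{Ze} E. C. Zeeman, {\em Relative simplicial approximation}, Proc.
Cambridge Philos. Soc. 60 (1964).

\end{thebibliography}

\end{document}
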